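# Exponential mixing for the white-forced damped KdV equation on the line, for arbitrary damping and force

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ekren, Kukavica and Ziane proved that the stochastic damped KdV equation on $\mathbb R$ has an invariant measure. We prove that it is unique and exponentially mixing in $L^2(\mathbb R)$, for every damping $\lambda>0$ and every deterministic force $f\in L^2(\mathbb R)$, under conditions on the noise alone. One Brownian motion with profile $\operatorname{sech}x$ suffices, at any amplitude. So do two Brownian motions acting on an arbitrarily short interval.

## 1. Introduction

Let $H=L^2(\mathbb R;\mathbb R)$, with norm $\|\cdot\|$, and let $W$ be a cylindrical Wiener process on $H$. We study
$$du+(u_{xxx}+uu_x+\lambda u)\,dt=f\,dt+\Phi\,dW,\qquad x\in\mathbb R,\tag{1.1}$$
under the standing assumptions
$$\lambda>0,\qquad f\in H,\qquad \Phi:H\to H^3(\mathbb R)\ \text{is Hilbert–Schmidt}.\tag{1.2}$$

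### Previous results

Ekren, Kukavica and Ziane [6] proved that an invariant measure exists on $H^1(\mathbb R)$. They assume that $\Phi$ is Hilbert–Schmidt into $H^\sigma$ for some $\sigma>3$, that $f\in H^3$, and that $\langle\cdot,f\rangle$ is continuous on $L^2_{\rm loc}$ (that is, $f$ has compact support). To my knowledge, neither uniqueness nor mixing has been proved for (1.1) on the line.

More is known on the torus.

* Glatt-Holtz, Martinez and Richards [7] proved unique ergodicity in $H^m$, $m\ge2$, when sufficiently many Fourier modes are forced. They proved exponential mixing when the damping is large.
* Chen, Xiang, Zhang and Zhao [4] proved exponential mixing in $L^2$ for *bounded* localized noise with sufficiently many modes. They state that exponential mixing for white-forced KdV with arbitrary damping is open.

For the white-forced Schrödinger equation with arbitrary damping, the known rates are polynomial. See Nersesyan and Pan [17] for the line with sufficiently many forced modes, and Liu, Lu and Shi [15] for $\mathbb T^3$ with finite-rank noise.

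### New results

Let $\mathcal S$ be the Schwartz space and $\mathcal E=\operatorname{Ran}\Phi\cap\mathcal S$. Let $\mathcal B$ be the smallest linear space containing $\mathcal E$ and stable under the maps $a\mapsto(\phi a)'$, $\phi\in\mathcal E$.

A *bump* is a function $a\in\mathcal S$, $a\ge0$, with exactly one critical point in $\{a>0\}$, at which $a''\ne0$. Our hypotheses are:

**(A)** For some nonempty open interval $I$, the closure of $\operatorname{Ran}\Phi+\mathcal B$ in $H$ contains $\chi'$ for all $\chi\in C_c^\infty(I)$.

**(B)** The closure of $\operatorname{Ran}\Phi$ in $H$ contains a bump, or $f=0$.

**Theorem 1.** *Assume (1.2).*

*(i) Equation (1.1) has an invariant probability measure $\mu$ on $H$ with $\int e^{\theta\|u\|^2}d\mu<\infty$ for some $\theta>0$.*

*(ii) If (A) and (B) hold, then $\mu$ is the only invariant probability measure. There are $C,c>0$ such that, for all $u_0\in H$, $t\ge0$ and Lipschitz $\varphi:H\to\mathbb R$,*
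$$\Big|\mathbb E\,\varphi(u(t))-\int\varphi\,d\mu\Big|\le Ce^{-ct}(1+\|u_0\|^2)\operatorname{Lip}\varphi .$$

**Corollary 2.** *The conclusion of (ii) holds for every $\lambda>0$ and every $f\in H$ in each of the following cases.*

*(a) $\operatorname{Ran}\Phi$ contains $\operatorname{sech}(k(x-x_0))$ for some $k>0$ and $x_0\in\mathbb R$.*

*(b) $\operatorname{Ran}\Phi$ contains $\phi$ and $x\phi$, where $\phi$ is a bump. If $f=0$, any nonzero $\phi\in\mathcal S$ will do.*

*(c) The closure of $\operatorname{Ran}\Phi$ contains $C_c^\infty(I)$ for some nonempty open interval $I$.*

Case (b) covers the first two Hermite functions, and also rank-two noises with arbitrarily small support. The theorem settles the line version of the KdV question in [4]. I make no claim about the torus.

**Relation to [6].** The $H^1$ solutions of [6] coincide with ours (Section 3). So under (A) and (B), the measure of [6] is the unique invariant measure on $H^1$.

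**Some assumption on the noise is necessary.** Take $\lambda=1$ and $\Phi=0$. Choose a smooth $\eta$ with $\eta'\neq0$ on a compact interval, equal to $e^{x/2}\cos(\sqrt3x/2)$ to its left and to $e^{-x}$ to its right. Let $U=-(\eta'''+\eta)/\eta'$ on the interval and $U=0$ elsewhere. Then $U\pm\eta'$ are distinct steady states for the same $f\in\mathcal S$.

### Method and credits

The proof has three ingredients specific to KdV.

1. By scaling, the Lipschitz constant of the flow is at most $\exp(C(1+\sup_t\|u\|^2))$, up to noise terms. This matches the Gaussian tails of $\|u\|$ and makes the rate exponential (Section 2).
2. A borderline local smoothing estimate allows a Hörmander-type argument at $L^2$ regularity (Section 4).
3. For any $f$, a large force along one localized profile creates an N-shaped steady state with slope above $-2\lambda$. This state attracts all solutions (Section 5).

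Compensating a compact part of the linearization by controls with dense range is an idea from [13, 3]. It was developed for Gaussian noise in [14, 15], and [14] obtains a spectral gap for the wave equation in a power metric. Section 6 adapts this idea and the weak Harris method [9] to Lyapunov functions with noncompact sublevel sets.

I also use Ball's energy method [2] as in [6], the roughness of Brownian paths as in [16], and the oscillating controls of Agrachev and Sarychev [1]. Well-posedness in $L^2$ is known [5, 8], but we need the quantitative form proved below.

## 2. Pathwise estimates

Let $T(t)=e^{-t\partial_x^3}$ and fix $b=2/3$. The Bourgain space $X^{s,b}$ has norm $\|\langle\xi\rangle^s\langle\tau-\xi^3\rangle^b\hat v\|_{L^2}$. Write $X$ and $X^{-1}$ for the restrictions of $X^{0,b}$ and $X^{-1,b}$ to $t\in[0,1]$.

We use the standard Strichartz and smoothing estimates [11, 20]:
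$$\|v\|_{L^\infty_tL^2_x}+\|v\|_{L^8_{t,x}}\lesssim\|v\|_{X^{0,b}},\qquad \|q\|_{L^\infty_xL^2_t}\lesssim\|q\|_{X^{-1,b}},\tag{2.1}$$
$$\Big\|\int T(-s)F_x(s)\,ds\Big\|\lesssim\|F\|_{L^1_xL^2_t}.\tag{2.2}$$
On $[0,1]$, the solution of $v_t+v_{xxx}=F$ has restricted $X^{s,b}$ norm $\lesssim\|v(0)\|_{H^s}+\|F\|_{X^{s,b-1}}$. We also use the bilinear estimate of Kenig, Ponce and Vega [12], valid for $1/2<b\le3/4$:
$$\|(v_1v_2)_x\|_{X^{0,b-1}}\lesssim\|v_1\|_{X^{0,b}}\|v_2\|_{X^{0,b}}.\tag{2.3}$$

The embedding $X\subset L^2([0,1]\times[-R,R])$ is compact. Indeed, frequencies $|\xi|>N$ contribute $O(1/N)$ by (2.1), and Rellich's theorem applies to the rest.

Let $\mathcal W=C([0,1];H^3)\cap L^2(\mathbb R_x;C[0,1])$. Restrictions of $C_c^\infty(\mathbb R^2)$ functions are dense in both $X$ and $\mathcal W$. By (2.1),
$$\|(wv)_x\|_{L^2_{t,x}}\lesssim\|w\|_{\mathcal W}\|v\|_X,\qquad\|wq\|_{L^2_{t,x}}\lesssim\|w\|_{L^2_xL^\infty_t}\|q\|_{X^{-1}}.\tag{2.4}$$

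The next estimate will handle the adjoint equation.

**Lemma 2.1.** $\|(vq)_x\|_{X^{-1,b-1}}\lesssim\|v\|_{X^{0,b}}\|q\|_{X^{-1,b}}$.

*Proof.* Write $\xi=\xi_1+\xi_2$, $\tau=\tau_1+\tau_2$, $\sigma=\tau-\xi^3$ and $\sigma_j=\tau_j-\xi_j^3$. By duality, we must bound on $(L^2)^3$ the trilinear convolution form with multiplier
$$\frac{m}{\langle\sigma\rangle^{1-b}\langle\sigma_1\rangle^b\langle\sigma_2\rangle^b},\qquad m=\frac{|\xi|\langle\xi_2\rangle}{\langle\xi\rangle}.$$
Where $|\xi_2|\le10\langle\xi\rangle$, this is (2.3). Elsewhere $\Omega=\sigma_1+\sigma_2-\sigma=3\xi\xi_1\xi_2$ satisfies $|\Omega|\sim|\xi|\xi_2^2$, and $|\partial_{\xi_2}\Omega|\sim|\xi\xi_2|$ at fixed $\xi$.

In the region $|\Omega|\le3|\sigma|$, apply Cauchy–Schwarz at fixed $(\tau,\xi)$. It suffices to observe that
$$\frac{\xi^2\langle\sigma\rangle^{2b-2}}{\langle\xi\rangle^2}\int\frac{\xi_2^2\,d\xi_2}{\langle\sigma+\Omega\rangle^{2b}}\lesssim\frac{|\xi|^{1/2}\langle\sigma\rangle^{2b-2}}{\langle\xi\rangle^2}\int_{|\Omega|\le3|\sigma|}\frac{|\Omega|^{1/2}d\Omega}{\langle\sigma+\Omega\rangle^{2b}}\lesssim1 .$$

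In the remaining region, $|\sigma_j|\ge|\Omega|/3$ for $j=1$ or $2$. Then $\langle\sigma_j\rangle^{b}\gtrsim|\Omega|^{1/2}\langle\xi\rangle^{1/2}$, so $m\langle\sigma_j\rangle^{-b}\lesssim\langle\xi\rangle^{-1}$. Place factor $j$ in $L^2_{t,x}$, the other factor in $L^\infty_tL^2_x$, and the dual factor in $L^2_tH^1_x\subset L^2_tL^\infty_x$. ∎

For $I=[t_0,t_0+\delta]\subset[0,1]$, put
$$\|v\|_{X_I}=\|\delta^{1/6}v(t_0+\delta\,\cdot,\delta^{1/3}\cdot)\|_X .$$
Since $X=T(t)H^b(0,1;H)$ and $1/2<b<1$, we have $\|v\|_{X_I}\lesssim\|v\|_X$ uniformly in $I$. For the same reason, functions on adjacent intervals with matching end values can be glued.

The rescaling preserves $\|v\|_{L^\infty_tL^2_x}$ and $\|v_x\|_{L^\infty_xL^2_t}$. Rescaling the estimates above therefore bounds the right side of Duhamel's formula for
$$\eta_t+\eta_{xxx}+\lambda\eta+((v+w)\eta)_x=F\tag{2.5}$$
in $X_I$ by
$$C\|\eta(t_0)\|+C\delta^{1/2}\|F\|_{L^2_{t,x}}+C\delta^{1/2}\big(1+\|v\|_{X_I}+\|w\|_{\mathcal W}\big)\|\eta\|_{X_I}.\tag{2.6}$$
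Hence (2.5) is uniquely solvable in $X$ for $(v,w)\in X\times\mathcal W$. Its propagators $J_{s,t}$ on $H$ depend continuously on $(v,w)$ in operator norm, uniformly in $s\le t$. Moreover,
$$J_{0,1}-e^{-\lambda}T(1)\ \text{ is compact on }H.\tag{2.7}$$
For $v+w\in C_c^\infty$, this follows from Duhamel's formula, (2.2) and the compact embedding. The general case follows by density.

**Proposition 2.2.** *For $(v_0,w,G)\in H\times\mathcal W\times L^2_{t,x}$ there is a unique $v\in X$ with*
$$v_t+v_{xxx}+\lambda v+vv_x+(wv)_x=G,\qquad v(0)=v_0.\tag{2.8}$$
*The solution map is $C^1$ and bounded on bounded sets, and*
$$\frac d{dt}\|v\|^2=-\int(2\lambda+w_x)v^2\,dx+2\langle G,v\rangle.\tag{2.9}$$
*Two solutions with the same $w,G$ satisfy*
$$\|v(1)-\tilde v(1)\|\le e^{CM^2}\|v_0-\tilde v_0\|,\tag{2.10}$$
*where $M^2=1+\sup_t\|v\|^2+\sup_t\|\tilde v\|^2+\|w\|_{\mathcal W}^2+\|G\|_{L^2_{t,x}}$.*

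*Finally, suppose that a bounded sequence of data converges in distributions to data $(v_0,w,G)$. Then $v_n\to v$ in $L^2([0,1]\times[-R,R])$ for all $R$, and $v_n(t)\rightharpoonup v(t)$ for all $t$.*

*Proof.* If $M^2\ge1+\|v(t_0)\|^2+\|w\|_{\mathcal W}^2+\|G\|_{L^2}$, then (2.6) gives a contraction in a ball of radius $CM$ in $X_I$, with $\delta=cM^{-2}$.

To get (2.9), pair the equation with frequency truncations of $v$ and pass to the limit. The form $\int_0^t\langle(v_1v_2)_x,v_3\rangle$ is continuous on $X^3$ by (2.3), since $1-b<1/2$. It vanishes on the diagonal by density. The term containing $w$ is handled by (2.4). Gronwall's inequality now gives existence on $[0,1]$ and boundedness.

The difference of two solutions solves (2.5) with coefficient $(v+\tilde v)/2+w$. This gives uniqueness. It also shows that the difference grows by a bounded factor on each of $O(M^2)$ intervals, which is (2.10). The implicit function theorem gives $C^1$ dependence.

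In the last statement, the compact embedding shows that every weak limit point of $v_n$ in $X$ solves the limiting equation. Uniqueness identifies it. ∎

## 3. The Markov process and existence

The path $w=\Phi W|_{[0,1]}$ has a Gaussian law $\gamma$ on the separable Banach space $\mathcal W_0=\{w\in\mathcal W:w(0)=0\}$. This follows from Doob's inequality, applied in $H^3$ and at each $x$. The Cameron–Martin directions are $\iota h=\Phi\int_0^\cdot h$, with $h\in L^2(0,1;H)$.

For $w\in\mathcal W_0$ and a force $g\in L^2_{t,x}$, solve (2.8) with $v_0=u_0$ and $G=g-w_{xxx}-\lambda w-ww_x$. Put $u=v+w$ and $S(u_0,w,g)=u(1)$. We abbreviate $S(u_0,w)=S(u_0,w,f)$. By uniqueness,
$$S(u_0,w+k,g)=S(u_0,w,g+k_t)\qquad\text{for }k\in H^1(0,1;H^3),\ k(0)=0.\tag{3.1}$$

Iterating over unit intervals defines the solution of (1.1). It is a Markov process on $H$ with a Feller semigroup $P_t$. Any mild solution in $C_tH^1$ is this solution, because then $(\partial_t+\partial_x^3)(u-w)\in L^2_{t,x}$ and so $u-w\in X$.

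Let $Y=\|u\|^2$ and $B=\|\Phi\|_{HS(H,H)}^2$. Combine (2.9) with Itô's formula for $2\langle v,w\rangle+\|w\|^2$, using $v\in C^1_tH^{-3}$. This gives
$$dY=(-2\lambda Y+2\langle f,u\rangle+B)\,dt+2\langle u,\Phi\,dW\rangle.\tag{3.2}$$
The drift is at most $-\frac32\lambda Y+C$, and the quadratic variation is at most $4BY\,dt$.

Set $\theta=\lambda/(4B+1)$ and $V(u)=e^{\theta\|u\|^2/2}$. The process $\exp(\theta_sY_s-C\int_0^s\theta_r\,dr)$ is a supermartingale on $[0,t]$, both for $\theta_s=\theta e^{\lambda(s-t)}$ and for $\theta_s=\theta$. Consequently,
$$P_t(V^2)\le C_1V^{2e^{-\lambda t}},\qquad\mathbb EY_t\le e^{-\lambda t}Y_0+C,\qquad\mathbb P\Big(\sup_{s\le1}Y_s\ge Y_0+C+y\Big)\le e^{-\theta y}.\tag{3.3}$$

**Lemma 3.1.** *The family $\{P_t(0,\cdot)\}_{t\ge0}$ is tight. For each $\varepsilon>0$ there is a compact $K\subset H$ such that, for every open $O\supset K$ and every $R$,*
$$\sup_{\|u\|\le R}P_t(u,O^c)\le\varepsilon\quad\text{for all large }t.$$

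*Proof.* Let $\mathcal M$ be the set of probability measures with $\nu(V^2)\le2C_1$. We claim that if $\nu_n\in\mathcal M$ and $t_n\to\infty$, then $\mu_n=\nu_nP_{t_n}$ has a convergent subsequence.

Let $\mathcal C$ consist of the sequentially weakly continuous $F:H\to\mathbb R$ with $|F|\lesssim1+\|\cdot\|^2$. Proposition 2.2 and (3.3) give $P_t\mathcal C\subset\mathcal C$. Balls are weakly compact and metrizable, so (3.3) and a diagonal argument give a subsequence along which
$$\nu_nP_{t_n-k}(F)\to\mu^k(F)\qquad(F\in\mathcal C,\ k=0,1,\dots).$$
The probability measures $\mu^k$ have uniformly bounded second moments, and $\mu^0=\mu^kP_k$.

By (3.2), $P_k\|\cdot\|^2=e^{-2\lambda k}\|\cdot\|^2+F_k$ with $F_k\in\mathcal C$. Hence
$$\limsup_n\big|\mu_n(\|\cdot\|^2)-\mu^0(\|\cdot\|^2)\big|\le Ce^{-2\lambda k}$$
for every $k$, so the second moments converge. For finite-rank orthogonal projections $\Pi_N\uparrow\mathrm{Id}$, it follows that $\lim_N\lim_n\int\|u-\Pi_Nu\|^2d\mu_n=0$. If $F$ is bounded and Lipschitz, then $F\circ\Pi_N\in\mathcal C$, and so $\mu_n(F)\to\mu^0(F)$. This proves the claim. With continuity in $t$, it gives the first assertion.

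The set of all limits arising in the claim is relatively compact, since any sequence in it is asymptotic to some sequence $\nu_nP_{t_n}$. By Prokhorov's theorem, some compact $K$ has mass greater than $1-\varepsilon$ under all these limits. By (3.3), $P_t(u,\cdot)\in\mathcal M$ for $\|u\|\le R$ and large $t$. If the second assertion failed, one of the limits would therefore give mass at least $\varepsilon$ to the closed set $O^c$, a contradiction. ∎

The Krylov–Bogoliubov theorem and (3.3) now prove Theorem 1(i).

## 4. Dense range of the noise derivative

Write $\Delta_hg(t)=g(t+h)-g(t)$.

**Lemma 4.1.** *Let $a\in\mathcal S$, $v\in X^{0,b}$ and $q\in X^{-1,b}$. Then $\Lambda(v,q)(t)=\int avq\,dx$ satisfies $\|\Delta_h\Lambda(v,q)\|_{L^1_t}=o(h^{1/2})$ as $h\downarrow0$.*

*Proof.* For Schwartz $v,q$ the norm is $O(h)$. By density, it suffices to prove a uniform bound $O(h^{1/2})$ for $v,q$ of unit norm.

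Split at frequency $N=h^{-1/2}$. By (2.1), both $\Lambda(v_{>N},q)$ and
$$\Lambda(v_{\le N},q_{>N})=-\int(av_{\le N})_x\,\partial_x^{-1}q_{>N}\,dx$$
are $O(1/N)$ in $L^1_t$. So we may assume that $v$ and $q$ have frequencies at most $N$.

By Plancherel's theorem,
$$\|v(\cdot+h)-T(h)v\|_{L^2_{t,x}}+\|q(\cdot+h)-T(h)q\|_{L^2_tH^{-1}}\lesssim h^b.$$
By (2.1), $aq$ is bounded in $L^2_{t,x}$ and $aT(h)v$ is bounded in $L^2_tH^1$. Thus $\Lambda(v,q)(\cdot+h)$ differs from $\Lambda(T(h)v,T(h)q)$ by $O(h^b)$ in $L^1_t$.

Finally, with $v^s=T(s)v$ and $q^s=T(s)q$,
$$\partial_s\Lambda(v^s,q^s)=\int(a'''v^sq^s-3a'v^s_xq^s_x)\,dx .$$
This is $O(N)$ in $L^1_t$ by (2.1). Integration over $0\le s\le h$ gives $O(h^{1/2})$. ∎

**Lemma 4.2.** *For $\gamma$-almost every $w$, the following holds simultaneously for all $k\in L^2(0,1;H^{-3})$. Along $h=2^{-n}$,*
$$N_h(k):=h^{-1/2}\int_0^{1-h}|\langle k,\Delta_hw\rangle|\,dt\longrightarrow\sqrt{2/\pi}\int_0^1\|\Phi^*k\|\,dt.$$

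*Proof.* For a deterministic step function $k$, the mean has this limit. The variance is $O(h)$, because increments at times more than $h$ apart are independent. Similarly, $h^{-1}\int\|\Delta_hw\|_{H^3}^2dt$ has bounded mean and variance $O(h)$.

By Borel–Cantelli, almost surely the seminorms $N_h$ converge on a countable dense set and are uniformly bounded on $L^2(0,1;H^{-3})$. The claim follows. ∎

The next lemma is a low-regularity form of the unique continuation theorem of Saut and Scheurer [19].

**Lemma 4.3.** *Let $u\in L^8_{\rm loc}$ and $q\in L^2_{\rm loc}$ satisfy $q_t+q_{xxx}+(uq)_x=0$ on $(0,1)\times\mathbb R$. If $q=0$ on $(0,1)\times I$ for a nonempty open interval $I$, then $q=0$.*

*Proof.* We first prove a Carleman estimate. Suppose that $g_t+g_{xxx}=\sum_{j=0}^2\partial_x^jF_j$, with all functions supported in a fixed compact set. Then for $\beta\ge1$,
$$\|e^{-\beta x}g\|_{L^2}\lesssim\beta^{-5/8}\sum_{j=0,1}\|e^{-\beta x}F_j\|_{L^{8/5}}+\|e^{-\beta x}F_2\|_{L^2}.\tag{4.1}$$

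Take the Fourier transform in $t$. For $\tau\ne0$, a fundamental solution of $\partial_x^3+i\tau$ is
$$K_\tau(x)=\sum_{z^3=-i\tau}\frac{e^{zx}}{3z^2}\,\epsilon_z(x),$$
where $\epsilon_z=1_{x>0}$ if $\operatorname{Re}z\le\beta$, and $\epsilon_z=-1_{x<0}$ otherwise. It satisfies
$$|e^{-\beta x}\partial_x^jK_\tau|\lesssim(\beta+|\tau|^{1/3})^{j-2},\qquad j=0,1,2.$$
This is immediate if $|\tau|^{1/3}\ge\beta/2$. Otherwise $K_\tau$ is supported in $x\ge0$, and its power series gives $|\partial_x^jK_\tau|\le x^{2-j}e^{\beta x/2}$. Since $\|(\beta+|\tau|^{1/3})^{-1}\|_{L^8_\tau}\lesssim\beta^{-5/8}$, the Minkowski, Hölder and Hausdorff–Young inequalities give (4.1).

Now assume $0\in I$. Both $q1_{x>0}$ and $q1_{x<0}$ are solutions. By the symmetry $(t,x)\mapsto(1-t,-x)$, it suffices to treat $q$ supported in $x\ge0$.

Let $\psi(t)=1/(t(1-t))$. Replace $q$ by $q(t,x-\psi)$ and $u$ by $u(t,x-\psi)+\psi'$. The equation is preserved, and now $q$ is supported in $x\ge\psi(t)$.

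Fix $L$ and a smooth $\chi(x)$ equal to $1$ for $x\le L$ and to $0$ for $x\ge L+1$. Then $g=\chi q$ has compact support in $(0,1)\times\mathbb R$, and
$$g_t+g_{xxx}=-(ug)_x+(\chi'u+\chi''')q-3(\chi''q)_x+3(\chi'q)_{xx}.$$
Since $u\in L^8_{\rm loc}$, the first term on the right is absorbed in (4.1) for large $\beta$. The others are supported in $x\ge L$. So $\|e^{-\beta(x-L)}g\|_{L^2}$ stays bounded as $\beta\to\infty$, and $q=0$ for $x<L$. Since $L$ is arbitrary, $q=0$. ∎

**Proposition 4.4.** *Assume (A). For $\gamma$-almost every $w$ and every $u_0\in H$, the operator $A=D_wS(u_0,w)\,\iota$ has dense range in $H$.*

*Proof.* Take $w$ as in Lemma 4.2 and write $u=v+w$. By (3.1), $Ah=\int_0^1J_{t,1}\Phi h(t)\,dt$. Let $p_1\perp\operatorname{Ran}A$, and put $p(t)=J_{t,1}^*p_1$ and $q=p_x$. We claim that
$$p\in C([0,1];H),\qquad q\in X^{-1},\qquad p_t+p_{xxx}+uq=\lambda p.\tag{4.2}$$

For $u$ and $p_1$ in $C_c^\infty$, this is the classical adjoint equation. In general, the backward problem $q_t+q_{xxx}+(uq)_x=\lambda q$, $q(1)=p_1'$, is uniquely solvable in $X^{-1}$, continuously in $(v,w,p_1)$. This follows from Lemma 2.1 and (2.4), because rescaling an interval of length $\delta$ to unit length makes the relevant norms of the coefficients $O(\delta^{1/2})$. Since $J_{t,1}$ is also continuous in $(v,w)$, approximation gives (4.2).

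By (2.1), $\langle x\rangle^{-1}uq\in L^2_tL^1_x$. Hence $\langle x\rangle^{-1}p\in H^1(0,1;H^{-3})\cap L^\infty(0,1;H)$, and interpolation gives
$$\|\langle x\rangle^{-1}\Delta_hp\|_{L^2_tH^{-2}}\lesssim h^{2/3}.\tag{4.3}$$

The closed space $\mathcal N=\{a\in H:\langle p(t),a\rangle=0\text{ for all }t\}$ contains $\operatorname{Ran}\Phi$. Let $a\in\mathcal N\cap\mathcal S$. Testing (4.2) against $a$ gives
$$\langle aq,w\rangle=\langle p,a'''\rangle-\Lambda(v,q)\quad\text{for a.e. }t.$$
By (4.3) and Lemma 4.1, the increments of the right side are $o(h^{1/2})$ in $L^1(0,1-h)$. The increment of the left side is
$$\langle aq(t),\Delta_hw(t)\rangle-\langle\Delta_hp(t),(aw(t+h))_x\rangle ,$$
whose last term is $O(h^{2/3})$ in $L^1_t$ by (4.3). Thus $N_h(aq)\to0$, and Lemma 4.2 gives $\Phi^*(aq)=0$. This means that $(\phi a)'\in\mathcal N$ for all $\phi\in\mathcal E$.

Therefore $\mathcal B\subset\mathcal N$. By (A), $q=0$ on $(0,1)\times I$. Lemma 4.3, applied to $e^{-\lambda t}q$, gives $q=0$. So $p_1'=0$, and $p_1=0$. ∎

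## 5. A globally attracting N-wave

**Proposition 5.1.** *Let $a$ be a bump, $\lambda>0$ and $f\in H$. There are $c>0$ and $U\in H^3$ such that*
$$U'''+UU'+\lambda U=f-c^2aa',\qquad\inf U'>-2\lambda.$$

The profile $U$ rises steeply near the maximum of $a$. On either side it follows a long ramp of slope about $-\lambda$, which joins zero in a corner layer.

*Proof.* After translation and the scaling $U=\lambda^{2/3}\tilde U(\lambda^{1/3}x)$, we may assume that $\lambda=1$ and $\max a=a(0)=1$. Write
$$\mathcal K(U)=U'''+UU'+U=y''+Uy,\qquad y=1+U'.$$
Fix a small $\varepsilon>0$. Steps 1–3 build an approximate solution, and Step 4 corrects it.

**Step 1: the right corner.** By the stable manifold theorem, $\mathcal K(U)=0$ has a solution asymptotic to $e^{-x}$ at $+\infty$, together with its derivatives. Translate it so that $U>0$, $-1<U'<0$ and $U''>0$ on $[0,\infty)$. The Sonin function $E=y^2+y'^2/U$ satisfies
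$$E'=-y'^2U'/U^2,\qquad E(+\infty)=1.$$
So $\theta_0=E(0)^{1/2}<1$. By a continuity argument, the solution extends to all $x\le0$, with $E$ nondecreasing and $|y|\le\theta_0$ there. In particular $U\sim\langle x\rangle$ for $x\le0$.

We show that $E(-\infty)=0$. The formula for $E'$ gives $\int_{-\infty}^0y'^2/U^2<\infty$. Integrating $y^2/U=-yy''/U^2$ by parts, with $|y'|\le\sqrt U$, gives $\int_{-\infty}^0y^2/U<\infty$. Thus $\int_{-\infty}^0E/U<\infty$, which forces $E(-\infty)=0$.

Let $\chi(x)=\chi_1(x/L)\in[0,1]$ be a smooth cutoff, equal to $1$ for $x\ge-L$ and to $0$ for $x\le-2L$. Define $U_+$ by $U_+'=\chi y-1$ and $U_+=U$ on $[-L,\infty)$. Put $\omega=(E(-L)/L)^{1/2}$. On $[-2L,-L]$, integration by parts gives
$$U_+-U=-\int_x^{-L}(1-\chi)\frac{y''}U=O(\omega).$$
Hence $\mathcal K(U_+)=2\chi'y'+\chi''y+(U_+-U)\chi y$ is $O(\omega)$ on this interval and zero elsewhere. For large $L$, we get $\|\mathcal K(U_+)\|\le\varepsilon$.

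The function $U_+$ has slope $-1$ near $-\infty$, satisfies $|U_+'+1|\le\theta_0$ on $x\le0$, and does not depend on $L$ on $x\ge0$.

**Step 2: the left corner.** We use shooting, as Hastings and McLeod [10] did for Painlevé II. For large $L$ and $\beta>0$, solve $\mathcal K(U)=0$ backward from
$$U(L)=-L,\qquad y(L)=0,\qquad y'(L)=-\beta.$$
Let $B_1$ be the set of $\beta$ for which $y$ has a zero in $x<L$. Let $B_2$ be the set for which the solution enters $\{y>1,\ y'<0,\ U<0\}$ before any such zero. This region is invariant as $x$ decreases, and zeros of $y$ are simple. So $B_1$ and $B_2$ are open and disjoint.

Small $\beta$ lie in $B_1$, since $y/\beta$ tends to a nonzero solution of Airy's equation $\eta''=x\eta$. Also $L^{-2}\in B_2$ for large $L$. Indeed, while $y\ge0$ we have $U\le-x$, so $y''\ge(L-1)y$ on $[L-1,L]$, and $y$ exceeds $1$ there. By connectedness, some $\beta\in(0,L^{-2})$ lies in neither set. Fix it.

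Then $y>0$ for $x<L$, and $U+x$ is increasing. Blow-up at a finite point would force $U\to-\infty$ with $y$ unbounded, and hence $\beta\in B_2$. So the solution exists on $(-\infty,L]$, with $U'\ge-1$. Moreover $U\le1+\pi^2$. Otherwise $U>\pi^2$ on a unit interval, where $y$ would have a zero by Sturm's theorem.

The function $\mathcal G=UU''-\frac12U'^2+\frac13U^3$ satisfies
$$\mathcal G'=-U^2,\qquad\mathcal G\le\tfrac12(U^2)''+\tfrac13U^3.$$
For translates of a fixed nonzero test function $\psi\ge0$, it follows that
$$\int\mathcal G\psi^6\le\int\Big(C(U\psi^2)^2+\tfrac13(U\psi^2)^3\Big)\le C',$$
because $U$ is bounded above. So the monotone function $\mathcal G$ is bounded above, and $U\in L^2(-\infty,0)$. Since $U'\ge-1$, $U$ is then bounded. The equation and interpolation on unit intervals give $U\in H^3(-\infty,0)$.

For $x>L$, extend $U$ by $-x-\beta\zeta(x-L)$, where $\zeta\in C_c^\infty(-1,1)$ equals $x^2/2$ near $0$. Call the result $U_-$. It lies in $H^3_{\rm loc}$ and equals $-x$ near $+\infty$. For large $L$,
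$$U_-\le1+\pi^2,\qquad U_-'\ge-\tfrac32,\qquad\|\mathcal K(U_-)\|=O(\beta L)\le\varepsilon.$$

**Step 3: the core.** The function $\Theta=\operatorname{sgn}(x)\sqrt{1-a^2}$ is smooth, and $\Theta\Theta'=-aa'$. The set $\{a>0\}$ is an interval on which $\Theta'>0$. Outside it, $\Theta=\pm1$.

Choose $f_1\in C_c^\infty$ with $\|f-f_1\|\le\varepsilon$, and define the smooth functions
$$\Theta_0=-\frac1\Theta\int_0^x(\Theta'''+\Theta),\qquad\Theta_1=\frac1\Theta\int_0^x(f_1-\mathcal K(\Theta_0)),\qquad Z_0=c\Theta+\Theta_0+c^{-1}\Theta_1.$$
The functions $\Theta'$, $\Theta_0'+1$ and $\Theta_1'$ are Schwartz. Direct calculation gives
$$\mathcal K(Z_0)=f_1-c^2aa'+c^{-1}\big(\Theta_1'''+(\Theta_0'+1)\Theta_1+\Theta_0\Theta_1'\big)+c^{-2}\Theta_1\Theta_1'.$$
We have $\Theta_0'=-1$ on $\{a=0\}$. So $\{\Theta_0'\le-5/4\}$ is a compact subset of $\{\Theta'>0\}$, and $Z_0'\ge-3/2$ for large $c$.

As $x\to\pm\infty$, $Z_0$ rapidly approaches a line $l_\pm-x$, with $l_\pm=\pm c+O(1)$. Interpolate between $Z_0$ and these lines by a cutoff on $c/4\le|x|\le c/2$. The resulting errors are smaller than any power of $1/c$. For $\pm x\ge c/2$, continue with the translate of $U_\pm$ that matches the line.

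Call the resulting function $Z\in H^3$, and define $x_+$ by $Z=U_+(\cdot-x_+)$ on $x\ge c/2$. Fix $d\in(0,1/2)$ with $a>0$ on $[-d,d]$. For $c$ large, depending on $\varepsilon$, the residual $r=f-c^2aa'-\mathcal K(Z)$ satisfies $\|r\|\le4\varepsilon$, and:

* **(Z1)** $Z'\ge-2+2\kappa$ on $\mathbb R$.
* **(Z2)** $Z'\ge c/C_0$ on $[-d,d]$, and $|Z|\le C_0c$ on $[-1,1]$.
* **(Z3)** $Z\le C_0$ on $(-\infty,0]$, and $|Z|\le C_0$ on $[x_+,\infty)$.
* **(Z4)** $Z\ge(1+x_+-x)/C_0$ on $[d,x_+]$.

The constants $\kappa,C_0>0$ do not depend on $\varepsilon$ or $c$. For (Z3) and (Z4), use Steps 1–2 together with $x_+\le2c$ and $\operatorname{sgn}(x)Z\gtrsim c$ on $d\le|x|\le c/2$.

**Step 4: the exact solution.** For every $F\in H$, the equation $\mathcal K(U)=F$ has a solution in $H^3$. On circles of length $2n$, this follows from the Leray–Schauder theorem and the a priori bounds
$$\|U\|\le\|F\|,\qquad\|U'''\|\le2\|F\|+C\|U\|^{3/2}\|U\|_{H^3}^{1/2}.$$
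These bounds are uniform in $n$, so we can let $n\to\infty$.

Take $F=f-c^2aa'$ and $e=U-Z$. Implied constants below do not depend on $\varepsilon$ or $c$. Set
$$k=e''+Ze+\tfrac12e^2,\qquad\mathcal F=2ee''-e'^2+Ze^2+\tfrac23e^3.$$
Then $k'=r-e$ and $\mathcal F'=2er-(2+Z')e^2$. Since $\mathcal F(\pm\infty)=0$, (Z1) gives
$$\|e\|+\|k'\|\lesssim\varepsilon,\qquad\sup|\mathcal F|\lesssim\varepsilon^2.\tag{5.1}$$

*The core and the right tail.* Consider a unit interval on which $|Z|\le M$, with $M\ge1$. Integrating $k$ against a test function and using (5.1) gives $|k|\lesssim M\varepsilon$ there. Then $\|e''\|_{L^1}\lesssim M\varepsilon$ on the interval, so $|e|+|e'|\lesssim M\varepsilon$. By (Z2), $U'>0$ on $[-d,d]$ when $\varepsilon$ is small. By (Z3), $|k|+|e|+|e'|\lesssim\varepsilon$ on $[x_+,\infty)$.

*The right ramp.* On $[d,x_+]$, (5.1) and (Z4) give $k^2\lesssim\varepsilon^2Z$. Wherever $|e|\le1/C_0$ on this interval,
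$$e'^2=-\mathcal F+2ek-(Z+e/3)e^2\le|\mathcal F|+2k^2/Z\lesssim\varepsilon^2.$$
Also $|e(x)|\le\|e\|+\sup_{[x,x+1]}|e'|$. A continuity argument, moving left from $x_+$, gives $|e|+|e'|\lesssim\varepsilon$ on $[d,x_+]$.

*The left side.* Suppose that $|e'|$ reaches $\kappa$ on $(-\infty,-d]$, and let $x_1$ be the smallest point where it does. Let $x_2\ge x_1$ be the first zero of $e''$. Then $|e'|$ increases on $[x_1,x_2]$. Since $\|e\|\lesssim\varepsilon$, we have $x_2-x_1<d$ for small $\varepsilon$, so $x_2<0$.

Put $D=|e'(x_2)|=\max_{x\le x_2}|e'|\ge\kappa$. Then $|e(x_2)|^3\le3D\|e\|^2$. Evaluating $\mathcal F$ at $x_2$ and using (Z3) gives
$$D^2\lesssim\varepsilon^2+(D\varepsilon^2)^{2/3}+D\varepsilon^2.$$
Hence $D\lesssim\varepsilon$, a contradiction for small $\varepsilon$.

We have shown that $|e'|\le\kappa$ outside $[-d,d]$, and that $U'>0$ inside. By (Z1), $U'\ge-2+\kappa$ everywhere. ∎

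**Proposition 5.2.** *Assume (B). There is $U\in H$ with the following property. For all $R,\varepsilon>0$ there are $n\ge1$ and $p>0$ such that $P_n(u,B(U,\varepsilon))\ge p$ whenever $\|u\|\le R$.*

*Proof.* Take a bump $a\in\overline{\operatorname{Ran}\Phi}$, and take $c,U$ from Proposition 5.1. If $f=0$, take instead $a=0$, $c=0$ and $U=0$. Let $\Sigma(u)=S(u,0,f-c^2aa')$. The difference between a solution with this force and $U$ solves (2.8) with $w=U$ and $G=0$. So (2.9) gives, for some $\kappa'>0$,
$$\|\Sigma^m(u)-U\|\le e^{-\kappa'm}\|u-U\|.$$

We show that $\Sigma(u)\in\operatorname{supp}P_1(u,\cdot)$. Every $\iota h$ lies in $\operatorname{supp}\gamma$. By (3.1) and continuity, $\operatorname{supp}P_1(u,\cdot)$ therefore contains $S(u,0,f+g)$ for all $g\in L^2(0,1;\overline{\operatorname{Ran}\Phi})$. In particular it contains $S(u,w_j)=v_j(1)$, where
$$w_j=\sqrt2\,c\sin(2\pi jt)\,a .$$

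As $j\to\infty$, we have $w_j\rightharpoonup0$ and $G_j\rightharpoonup f-c^2aa'$. Proposition 2.2 gives $v_j(1)\rightharpoonup\Sigma(u)$, together with local strong convergence of $v_j$. The $G_j$ are dominated by a fixed function in $L^2(\mathbb R)$, and $|\partial_xw_j|\le2c|a'|$. We can therefore pass to the limit in
$$\|v_j(1)\|^2=e^{-2\lambda}\|u\|^2+\int_0^1e^{-2\lambda(1-t)}\Big(2\langle G_j,v_j\rangle-\int\partial_xw_j\,v_j^2\,dx\Big)dt.$$
This gives $\|v_j(1)\|\to\|\Sigma(u)\|$. So $v_j(1)\to\Sigma(u)$ strongly, as required.

By the Feller property, $\Sigma^m(u)\in\operatorname{supp}P_m(u,\cdot)$ for all $m$. Take $K$ from Lemma 3.1 with tolerance $1/2$, and choose $m$ with $\Sigma^m(K)\subset B(U,\varepsilon)$. The lower semicontinuous function $P_m(\cdot,B(U,\varepsilon))$ is positive on $K$. It therefore exceeds some $2p>0$ on an open set $O\supset K$. Lemma 3.1 and the Markov property finish the proof. ∎

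## 6. Proof of Theorem 1(ii)

**Lemma 6.1.** *There are constants $C_2,\alpha_0>0$ with the following property. For each compact $K\subset H$ there are a bounded open $O\supset K$ and constants $r,C_K>0$ such that, whenever $\|u-\tilde u\|\le r$, there exist a coupling $(u_1,\tilde u_1)$ of $P_1(u,\cdot)$ and $P_1(\tilde u,\cdot)$, a real random variable $\Gamma$ and an event $\Omega_0$ with*
$$\|u_1-\tilde u_1\|\le e^\Gamma\|u-\tilde u\|\ \text{ off }\Omega_0,\qquad\mathbb P(\Omega_0)\le C_K\|u-\tilde u\|1_O(u),\tag{6.1}$$
$$\mathbb E\Gamma\le-\lambda/4+C_2V(u)1_{O^c}(u),\qquad\mathbb E\big[(1+\Gamma^2)e^{\alpha_0|\Gamma|}V(u_1)\big]\le C_2V(u).\tag{6.2}$$

*Proof.* Let $w\sim\gamma$, $u_1=S(u,w)$ and $\|u-\tilde u\|\le1$. By (2.10), (3.3) and Fernique's theorem,
$$\|S(u,w)-S(\tilde u,w)\|\le e^\ell\|u-\tilde u\|,\qquad\ell=C\|u\|^2+\zeta,$$
where $\zeta\ge\lambda$ has an exponential moment bounded uniformly in $u,\tilde u$.

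We shall always have $|\Gamma|\le\ell$. By Cauchy–Schwarz and (3.3), the second expectation in (6.2) is then at most $Ce^{C\alpha_0\|u\|^2}V(u)^{e^{-\lambda}}$ for small $\alpha_0$. This is at most $C_2V(u)$ once $\alpha_0$ is small enough.

For $u\notin O$, use the same noise for both solutions, with $\Gamma=\ell$ and $\Omega_0=\emptyset$. It remains to construct $O$ and the coupling on it.

Fix $\bar u\in K$. For almost every $\bar w$, (2.7) and Proposition 4.4 give a bounded finite-rank operator $Q:H\to L^2(0,1;H)$ with
$$\|J_{0,1}+AQ\|<e^{-\lambda/2}.$$
To find $Q$, approximate the compact part of $J_{0,1}$ by a finite-rank operator with range in $\operatorname{Ran}A$. Since $S$ is $C^1$, there is $\bar r>0$ such that
$$\|S(\tilde u,w+\iota Q(\tilde u-u))-S(u,w)\|\le e^{-\lambda/2}\|u-\tilde u\|\tag{6.3}$$
for $u,\tilde u\in B(\bar u,\bar r)$ and $w\in B(\bar w,2\bar r)$.

Given $\varepsilon>0$, separability provides finitely many such triples $(w_j,r_j,Q_j)$, $1\le j\le m$, with $\gamma(\bigcup_jB(w_j,r_j))>1-\varepsilon$. Take a Lipschitz partition of unity $\chi_0,\dots,\chi_m$ on $\mathcal W_0$ such that $\chi_0=0$ on this union and $\chi_j=0$ outside $B(w_j,2r_j)$ for $j\ge1$.

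Put $k_0=0$ and $k_j=\iota Q_j(\tilde u-u)$. Given $w$, choose an index $j$ with probability $\chi_j(w)$. The law of $w+k_j$ is
$$\sum_{i=0}^m\chi_i(\cdot-k_i)\,\gamma(\cdot-k_i).$$
The Cameron–Martin formula gives $\|\gamma(\cdot-\iota h)-\gamma\|_{TV}\le\|h\|$, and the $\chi_i$ are Lipschitz. So this law is within $C\|u-\tilde u\|$ of $\gamma$ in total variation. By maximal coupling, on an enlarged probability space there is $\tilde w\sim\gamma$ such that $\Omega_0=\{\tilde w\ne w+k_j\}$ has probability at most $C\|u-\tilde u\|$.

Set $\tilde u_1=S(\tilde u,\tilde w)$. Let $\Gamma=-\lambda/2$ if $j\ge1$, and $\Gamma=\ell$ if $j=0$. For $u,\tilde u$ in a small ball about $\bar u$, (6.3) gives (6.1). Also,
$$\mathbb E\Gamma\le-(1-\varepsilon)\lambda/2+(\varepsilon\,\mathbb E\ell^2)^{1/2}\le-\lambda/4$$
if $\varepsilon$ was chosen small in terms of $\|\bar u\|$.

Finally, cover $K$ by finitely many of these balls with their radii halved. Let $O$ be their union, and let $r\le1$ be at most the smallest halved radius. ∎

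**A weight.** By (3.3), $P_1V\le V/2+C_3$. Put $\varepsilon_1=\lambda/(4C_3)$. For any open $O$, the function $F=C_2V1_{O^c}$ satisfies
$$P_nF(u)\le C_2C_1^{1/2}\,V(u)^{e^{-\lambda}}P_n(u,O^c)^{1/2},\qquad n\ge1.$$
Outside a large ball, the right side is at most $\varepsilon_1V(u)/4$.

Choose $K$ in Lemma 3.1 with $C_2(C_1\varepsilon)^{1/2}\le\varepsilon_1/4$. Then take $O$ from Lemma 6.1, and then take $n$ large. With these choices $P_nF\le\varepsilon_1V/4$ on all of $H$. Define
$$\Psi=\varepsilon_1V+\sum_{k=0}^{n-1}P_kF.$$
Then $\varepsilon_1V\le\Psi\le CV$, and (6.2) gives
$$\mathbb E\Gamma+P_1\Psi(u)-\Psi(u)\le P_nF(u)-\varepsilon_1V(u)/2\le-\varepsilon_1V(u)/4.$$

Let $\rho=1+\alpha\Psi$, where $0<\alpha\le\min(\alpha_0,1/2)$. Taylor's formula and (6.2) give
$$\mathbb E[e^{\alpha\Gamma}\rho(u_1)]\le\rho(u)-\alpha\varepsilon_1V(u)/4+C\alpha^2V(u).$$
Fix $\alpha$ small. Then for some $\kappa_1<1$,
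$$\mathbb E[e^{\alpha\Gamma}\rho(u_1)]\le\kappa_1\rho(u).\tag{6.4}$$

**Two seminorms.** Write $s=\|u\|^\alpha+\|\tilde u\|^\alpha$. For $0<\beta\le1$, set
$$[\varphi]=\sup_{u\ne\tilde u}\frac{|\varphi(u)-\varphi(\tilde u)|}{\rho(u)\|u-\tilde u\|^\alpha},\qquad|\varphi|_\beta=\sup_{u,\tilde u}\frac{|\varphi(u)-\varphi(\tilde u)|}{1+\beta s}.$$
By (3.3) and Jensen's inequality, there is $C_4\ge1$ with
$$P_t\|\cdot\|^\alpha\le e^{-\alpha\lambda t/2}\|\cdot\|^\alpha+C_4.\tag{6.5}$$
In particular, $|P_t\varphi|_1\le(1+2C_4)|\varphi|_1$.

Suppose that $\|u-\tilde u\|\le r$. Use (6.1) and (6.4) off $\Omega_0$. On $\Omega_0$, use Cauchy–Schwarz and the boundedness of $O$. This gives
$$|P_1\varphi(u)-P_1\varphi(\tilde u)|\le\kappa_1[\varphi]\rho(u)\|u-\tilde u\|^\alpha+C|\varphi|_1\|u-\tilde u\|^{1/2}.$$
If instead $\|u-\tilde u\|>r$, then $1+s\le C\rho(u)\|u-\tilde u\|^\alpha$. Hence $[P_1\varphi]\le\kappa_1[\varphi]+C|\varphi|_1$. By iteration,
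$$[P_n\varphi]\le\kappa_1[\varphi]+C_5|\varphi|_1\qquad\text{for all }n\ge1.\tag{6.6}$$

**Contraction.** Put
$$\delta=\frac{1-\kappa_1}{2C_5},\qquad\kappa_2=e^{-\alpha\lambda/2},\qquad s_0=\frac{4C_4}{1-\kappa_2}.$$
With $U$ from Proposition 5.2, choose $\varepsilon$ so that $(2\varepsilon)^\alpha\sup_{B(U,\varepsilon)}\rho\le\delta/2$. Take $n,p$ from that proposition with $R=s_0^{1/\alpha}$. Let
$$\beta=\frac{p^2}{8C_4},\qquad\|\varphi\|_*=\max(|\varphi|_\beta,\ \delta[\varphi]).$$

Suppose that $\|\varphi\|_*\le1$. By (6.6), $\delta[P_n\varphi]\le(1+\kappa_1)/2$. The oscillation of $\varphi$ on $B(U,\varepsilon)$ is at most $1/2$. So an independent coupling and (6.5) give
$$|P_n\varphi(u)-P_n\varphi(\tilde u)|\le1-\tfrac12p^21_{s\le s_0}+\beta(\kappa_2s+2C_4).$$
The right side is at most $1-p^2/4+\kappa_2\beta s$ if $s\le s_0$, and at most $1+\frac12(1+\kappa_2)\beta s$ if $s>s_0$. Therefore
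$$\|P_n\varphi\|_*\le\kappa_3\|\varphi\|_*\qquad\text{for some }\kappa_3<1.$$

Iterate this bound, integrate in $\tilde u$ against $\mu$, and use (6.5) for intermediate times. For bounded Lipschitz $\varphi$ we obtain
$$|P_t\varphi(u)-\mu(\varphi)|\le Ce^{-2ct}(1+\|u\|^\alpha)(\|\varphi\|_\infty+\operatorname{Lip}\varphi).$$
By dominated convergence, every invariant probability measure equals $\mu$.

For an unbounded 1-Lipschitz $\varphi$ with $\varphi(0)=0$, truncate at height $e^{ct}$. The truncation error is at most $e^{-ct}\|\cdot\|^2$, which is controlled by (3.3). This proves Theorem 1(ii). ∎

## 7. Proof of Corollary 2

Condition (B) is clear in all three cases, and (A) is clear in case (c).

**Case (a).** By an affine change of variable, take $\phi=\operatorname{sech}x$. Let $Da=(\phi a)'$ and $y=\sinh x$. Then $\phi\,\partial_x=\partial_y$, so
$$\phi\,D^n\phi=\partial_y^n\frac1{1+y^2}.$$
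Let $p\in H$ be orthogonal to $\mathcal B$. As a function of $y$, it lies in $L^1((1+y^2)^{-1}dy)$, and
$$\int p\,\partial_y^n(1+y^2)^{-1}dy=0\qquad\text{for all }n\ge0.$$
So all horizontal derivatives of the Poisson integral of $p$ vanish at the point $(0,1)$. By analyticity, the Poisson integral vanishes at height $1$. By the semigroup property it vanishes above that height, and hence everywhere. Thus $p=0$, and $\mathcal B$ is dense in $H$.

**Case (b).** Write $D_ha=(ha)'$ and $[g,h]=gh'-g'h$. Since $[D_g,D_h]=D_{[g,h]}$, the space
$$\mathfrak g=\{h\in\mathcal S:D_h\mathcal B\subset\mathcal B\}$$
is a Lie algebra. It contains $\phi$, $x\phi$ and $[\phi,x\phi]=\phi^2$.

Let $\mathcal R$ be the algebra of all $m\in\mathbb R+\mathcal S$ with $m\mathfrak g\subset\mathfrak g$. If $m\in\mathcal R$ and $g\in\mathfrak g$, then $gm'\in\mathcal R$, because $gm'h=[g,mh]-m[g,h]$.

We use a classical identity for vector fields on the line (see [18]), in which $\operatorname{Wr}$ is the Wronskian:
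$$\sum_{\pi\in S_3}\operatorname{sgn}(\pi)\,[g_{\pi1},[g_{\pi2},[g_{\pi3},h]]]=-2\operatorname{Wr}(g_1,g_2,g_3)\,h.$$
To check it, note that each term has three derivatives in total. Antisymmetry forces the orders $0,1,2$ on the $g_i$, and taking $h=1$ gives the constant.

It follows that $m_0=\operatorname{Wr}(\phi,x\phi,\phi^2)=\phi^3\phi''$ lies in $\mathcal R$. Hence so do $m_1=\phi m_0'$ and $m_2=xm_1$. The function $m_1$ is not identically zero. Otherwise $m_0'=0$, since $m_0'$ is a multiple of $\phi$. Then $m_0=0$, so $\phi\phi''=0$ and $\phi=0$.

Let $I$ be an open interval on which $m_1\neq0$, and let $\chi\in C_c^\infty(I)$. Choose a smooth $\psi$ vanishing near $0$ and equal to $1$ on $m_1(\operatorname{supp}\chi)$. The smooth function $F(s,t)=\psi(s)\,(\chi/\phi^2)(t/s)$ satisfies
$$F(m_1,m_2)\,\phi^2=\chi.$$
Approximate $F$ in $C^1$ on bounded sets by polynomials $F_n$. Then $F_n(m_1,m_2)\phi\in\mathfrak g$, so $(F_n(m_1,m_2)\phi^2)'\in\mathcal B$. These functions converge to $\chi'$ in $H$, which proves (A). ∎
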